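\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\lk}{\mathrm{lk}}

\title{A Massey product for lines and symplectic forms on rational 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

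\begin{abstract}
Gromov--Witten invariants are unchanged when a symplectic form is deformed, so they cannot decide whether two cohomologous, deformation equivalent forms are symplectomorphic. On simply connected six-manifolds it has not even been known whether such forms must be isotopic. We begin by attaching a secondary operation of Massey type to a pair of classes of minimal holomorphic spheres. It is preserved by symplectomorphisms but not by deformations.

Following Rubin-Blaier's work on the quantum Johnson homomorphism, we then evaluate this operation on the exceptional lines of a 3-fold blown up along curves, where it becomes the Johnson homomorphism of a pure braid. The outcome is a rational projective 3-fold with infinitely many symplectic forms which are cohomologous and deformation equivalent to one K\"ahler form, and no two of which are symplectomorphic.

Finally, we show that deformation does not imply isotopy even for the monotone form on $S^2\times S^2\times S^2$.
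\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $M$ be a closed manifold of dimension $2n$, and let $\omega_0$ and $\omega_1$ be symplectic forms on $M$ in the same cohomology class. There are three standard senses in which they might agree.

\begin{definition}
The two forms are \textbf{deformation equivalent} if they are joined by a path of symplectic forms, and \textbf{isotopic} if the path can be chosen in a fixed cohomology class. They are \textbf{symplectomorphic} if $\phi^*\omega_1=\omega_0$ for some diffeomorphism $\phi$, on which no condition is imposed.
\end{definition}

By Moser's theorem, isotopy implies the other two relations. The \emph{uniqueness problem} asks how far the cohomology class and the deformation class determine the form; see \cite{Sal} for a survey. On surfaces they determine it up to isotopy, and the same is true on four-manifolds with $b^+=1$ \cite{McD98,LL}. The first counterexamples are due to McDuff \cite{McD87}. She found cohomologous, deformation equivalent forms on $S^2\times S^2\times T^2$ which are symplectomorphic but not isotopic, and forms on an eight-manifold which are not even symplectomorphic. Both manifolds have infinite fundamental group, and her argument uses it. Seidel \cite{Sei14} used Fukaya categories to obtain simply connected examples. These are blow-ups of a product of K3 surfaces, of far higher dimension. Very recently, Smith and Ward \cite{SW} found infinitely many cohomologous, deformation equivalent, non-isotopic forms on the product of $S^2$ with a cubic 3-fold. That manifold is simply connected, monotone and eight-dimensional, and the forms are all symplectomorphic. Non-isotopic cohomologous forms are now also known on irrational ruled surfaces \cite{LWXZ} and on $T^4$ \cite{T4}, and these too are pullbacks of one another.

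This leaves out simply connected six-manifolds. Their smooth classification is well understood, and since Ruan's work \cite{Rua} their deformation classes have been told apart by Gromov--Witten invariants. Inside one deformation class and one cohomology class, however, no failure of uniqueness seems to have been found, either up to isotopy or up to symplectomorphism. Our main result is that uniqueness fails even up to symplectomorphism and finite ambiguity.

\begin{theorem}\label{thm:1}
For every $n\ge 3$ there is a smooth rational (hence simply connected) projective variety $M$ of complex dimension $n$, with smooth paths of symplectic forms
\[
\omega_k^s,\qquad 0<s\le 1,\qquad k=0,1,2,\dots,
\]
which have the following properties.
\begin{enumerate}
\item The forms $\omega_0^s$ are K\"ahler, and $[\omega_k^s]=[\omega_0^s]$ for all $k$ and $s$.
\item If $s<1$, then $\omega_k^s$ is isotopic to $\omega_0^s$.
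\item No two of the forms $\omega_k:=\omega_k^1$ are symplectomorphic. For $k\ge1$, the form $\omega_k$ is not K\"ahler for any complex structure.
\end{enumerate}
\end{theorem}

Thus the $\omega_k$ are cohomologous and deformation equivalent. They have homotopic almost complex structures and the same Gromov--Witten invariants in every genus. In the space of symplectic forms modulo diffeomorphisms, the single path $\omega_0^s$ has infinitely many limits as $s\to1$.

These forms are not monotone. For the question of isotopy, there is also a monotone example in dimension six.

\begin{theorem}\label{thm:2}
Let $\omega$ be the product form on $S^2\times S^2\times S^2$ whose factors have area one. There is a diffeomorphism $f$, acting trivially on cohomology, such that $f_*\omega$ is deformation equivalent to $\omega$ but not isotopic to it. In particular, $f$ is not isotopic to a symplectomorphism.
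\end{theorem}

The idea behind Theorem \ref{thm:1} comes from Rubin-Blaier's paper \cite{RB} on symplectic mapping class groups. He considers a 3-fold blown up along a curve, and a monodromy which is invisible to quantum cohomology. He detects it by a Massey product that counts exceptional lines, and this product reduces to a Johnson homomorphism. We apply the same plan to the symplectic form itself. Our product is simpler than his, and we construct it from scratch.

\begin{remark}
We prove nothing about dimension four. We also do not decide whether two monotone forms in one deformation class on a six-manifold are always symplectomorphic.
\end{remark}

\subsection{Organization of the paper}
The rest of this section introduces the invariant, states four auxiliary results, and deduces Theorem \ref{thm:1} from them. The invariant is constructed in Section \ref{sec:product} and the forms in Section \ref{sec:families}. Sections \ref{sec:lines}, \ref{sec:ambiguity} and \ref{sec:mainterm} contain one computation each: the moduli spaces, the ambiguity, and the value of the product. Section \ref{sec:spheres} proves Theorem \ref{thm:2} and can be read on its own.

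\subsection{Background: lines and their Gromov--Witten invariants}\label{subsec:background}
Let $(M,\omega)$ be a closed symplectic manifold of dimension $2n\ge6$ with $[\omega]$ integral. Cohomology has real coefficients unless we say otherwise.

\begin{definition}
A \textbf{line class} is a class $B\in H_2(M;\Z)$ with $\omega(B)=c_1(B)=1$.
\end{definition}

Let $J$ be an $\omega$-tame almost complex structure. Every non-constant $J$-holomorphic sphere has area at least one. Hence spheres in a line class $B$ are simple and cannot degenerate, and the classical theory \cite[\S\S3.1, 5.3]{MS} gives the following facts.
\begin{itemize}
\item If $J$ is regular for $B$, as a generic $J$ is, then the space $\MM_B$ of unparametrized $J$-spheres in the class $B$ is a closed oriented manifold of dimension $2n-4$. It carries an oriented $S^2$-bundle $\pi:\UU_B\to\MM_B$ with a smooth evaluation map $\ev:\UU_B\to M$.
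\item The spaces defined by two regular choices of $J$ are joined by a compact oriented cobordism, over which $\pi$ and $\ev$ extend.
\item For a fixed $J$, only finitely many line classes contain a $J$-sphere.
\end{itemize}
For $c\in H^j(M)$ put $c_B=\pi_*\ev^*c\in H^{j-2}(\MM_B)$, where $\pi_*$ is integration along the fibres. We use two ordinary Gromov--Witten invariants:
\begin{align}
d_B&=PD\big(\ev_*[\UU_B]\big)\in H^2(M),\\
GW_B(z,c)&=\int_{\MM_B}z_B\cup c_B,\qquad z\in H^3(M),\quad c\in H^{2n-3}(M).
\end{align}
An empty moduli space is regular, so $d_B\neq0$ for only finitely many $B$.

\subsection{A Massey product for pairs of line classes}

\begin{definition}\label{def:system}
A \textbf{defining system} $(a,b;B,B')$ consists of two classes $a,b\in H^2(M)$ and two line classes $B,B'$. They must satisfy the \textbf{vanishing condition}
\begin{equation}\label{eq:vanishing}
a\cup b=0,\qquad a(B)=b(B)=a(B')=b(B')=0,
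\end{equation}
and the \textbf{matching condition}
\begin{equation}\label{eq:matching}
GW_B=GW_{B'}\quad\text{on }H^3(M)\otimes H^{2n-3}(M).
\end{equation}
\end{definition}

Because of \eqref{eq:vanishing}, a cochain bounding $a\cup b$ can be inserted, with a correction term, into the first slot of $GW_B$. As with any Massey product, the answer depends on the bounding cochain. Here it changes by $GW_B(z,\cdot)$ for some $z\in H^3(M)$, and in our examples this ambiguity absorbs everything. We therefore insert the \emph{same} cochain for $B$ and for $B'$ and subtract. By \eqref{eq:matching} the ambiguity cancels.

\begin{proposition}\label{prop:product}
Every defining system determines a linear map
\[
\langle a,b,\cdot\,\rangle_{B,B'}:H^{2n-3}(M)\to\R .
\]
Symplectomorphisms carry defining systems to defining systems and preserve these maps.
\end{proposition}

\begin{proof}
This is proved in Section \ref{sec:product}.
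\end{proof}

\subsection{Outline of the main argument}

\subsubsection{Construction of the forms}
Let $T=\R^2/\Z^2$, with complex coordinate $\theta+it$, and let $D=\{x\in\C:|x|<8\}$. We will choose a rational surface $S$ which contains $T\times D$ as an open set. For an integer $k\ge0$, consider the pure braid
\begin{equation}\label{eq:braid}
x_1(t)=0,\qquad x_2(t)=3e^{2\pi ikt},\qquad x_3(t)=6 .
\end{equation}
It defines three disjoint tori $\Delta_i=\{(\theta,t,x_i(t))\}\subset S$. Let $Y_k$ be the blow-up of $S\times\P^1$ along
\[
\Delta_1\times\{0\},\qquad \Delta_2\times\{\infty\},\qquad \Delta_3\times\{0\},
\]
and let $p:Y_k\to S$ be the projection. The fibre of $p$ over a point of $\Delta_i$ is a union of two spheres. One is exceptional, and we call its class $F_i$. The other is the proper transform of $\P^1$, and we call its class $F_i'$. These spheres sweep out submanifolds $E_i$ and $E_i'$. We write $e_i=PD[E_i]$.

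\begin{proposition}\label{prop:forms}
There are smooth paths of symplectic forms $\omega_k^s$ on $Y_k$, for $0<s\le1$, and diffeomorphisms $Y_k\cong Y_0$, for which statements (1) and (2) of Theorem \ref{thm:1} hold. The class of $\omega_k=\omega_k^1$ is integral.
\end{proposition}

\begin{proof}
This is proved in Section \ref{sec:families}.
\end{proof}

The next three statements concern $(Y_k,\omega_k)$. They are proved in Sections \ref{sec:lines}, \ref{sec:ambiguity} and \ref{sec:mainterm} respectively.

\begin{lemma}\label{lem:lines}
The classes $F_i$ and $F_i'$ are line classes. Moreover $d_{F_i}=e_i$ and $d_{F_i'}=PD[E_i']$, and these are non-zero.
\end{lemma}

\begin{lemma}\label{lem:system}
The data $(e_2+e_3,\,e_2-e_3;\,F_1',\,F_1)$ form a defining system.
\end{lemma}

\begin{proposition}[The main term]\label{prop:mainterm}
The values of $\langle e_2+e_3,\,e_2-e_3,\,c\rangle_{F_1',F_1}$, as $c$ runs over $H^3(Y_k;\Z)$, form the subgroup $k\Z\subset\R$.
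\end{proposition}

\subsubsection{Proof of Theorem \ref{thm:1}}
A symplectomorphism need not respect our labelling of the classes, so we first remove the labels. Let $(M,\omega)$ be as in Section \ref{subsec:background}. Consider the quadruples $(B,B',C,C')$ of line classes such that $d_B,d_{B'},d_C,d_{C'}$ are non-zero and
\[
(d_C+d_{C'},\,d_C-d_{C'};\,B,\,B')
\]
is a defining system. There are finitely many. Each gives a subgroup of $\R$, namely the image of $H^{2n-3}(M;\Z)$ under the corresponding product. Let $\GG(M,\omega)$ be the set of these subgroups. It is a \emph{finite} set, and by Proposition \ref{prop:product} it depends only on the symplectomorphism type.

Take $n=3$ and $M=Y_0$, and transport the forms to $M$ by Proposition \ref{prop:forms}. Lemmas \ref{lem:lines} and \ref{lem:system} and Proposition \ref{prop:mainterm}, applied to the quadruple $(F_1',F_1,F_2,F_3)$, show that
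\begin{equation}\label{eq:kZ}
k\Z\in\GG(M,\omega_k).
\end{equation}

For $n>3$, take $M=Y_0\times\P^{n-3}$, and add to every form the Fubini--Study form whose lines have area one. For a product almost complex structure, the moduli spaces of the classes $F_i,F_i'$ are multiplied by $\P^{n-3}$ and remain regular. Since $H^1(Y_0)=H^5(Y_0)=0$, we have $H^3(M)=H^3(Y_0)$ and $H^{2n-3}(M)=H^3(Y_0)\otimes H^{2n-6}(\P^{n-3})$, also with integer coefficients. All the cochains used in Section \ref{sec:product} can be pulled back from the first factor. So the products take the same values as before, and \eqref{eq:kZ} still holds.

If $\omega_l$ is symplectomorphic to $\omega_k$, then \eqref{eq:kZ} gives $l\Z\in\GG(M,\omega_k)$. For a fixed $k$, this allows only finitely many $l\ge0$. Hence the $\omega_k$ represent infinitely many symplectomorphism types.

Only finitely many of these types are K\"ahler. Indeed, if $\omega_k$ is K\"ahler for some complex structure, then $[\omega_k]=c_1(L)$ for an ample line bundle $L$. The classes $[\omega_k]$ and $c_j(M,\omega_k)$ do not depend on $k$, so by Riemann--Roch neither does the Hilbert polynomial of $L$. By Matsusaka's theorem \cite{Mat}, there is an $m$ depending only on this polynomial such that $L^m$ is very ample and has no higher cohomology. All the resulting embeddings therefore lie in one Hilbert scheme. The locus of smooth varieties in it has finitely many connected components. By Moser's theorem, each component accounts for one symplectomorphism type.

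We keep $\omega_0$, choose one $\omega_k$ from each non-K\"ahler type, and renumber. \qed

\subsection{Connection with the Johnson homomorphism}
A pure braid acts on the free group $\langle g_1,g_2,g_3\rangle$ by conjugating each generator. Its first Johnson homomorphism is, up to sign, the map $g_i\mapsto\sum_{j\ne i}\lk_{ij}\,g_j\wedge g_i$, where the $\lk_{ij}$ are the linking numbers of the strands. The number $k$ in Proposition \ref{prop:mainterm} arises as $\lk_{12}-\lk_{13}$. Smooth topology forgets it, because the centres of the blow-up have codimension four and can be unbraided. The lines remember it.

This is the mechanism of \cite{RB}, where the second Johnson homomorphism of a surface plays the part of the linking numbers. The matrix Massey products used there to control the ambiguity have their counterpart in our pair of classes $(B,B')$.

Several other ingredients have earlier sources. The class $\hh$ of Section \ref{sec:product} is a de Rham version of McDuff's Hopf invariant \cite{McD87}. Smith and Ward \cite{SW} put that invariant in cohomological form and paired it with classes of the form $c_B$. In its basic form it depends on a fixed map from $M$ to a sphere or projective space, and is an invariant of isotopy. Here it is the subtraction that makes it an invariant of symplectomorphism. Braiding symplectic tori around an elliptic fibre is an idea of Fintushel and Stern \cite{FS}. Seidel \cite{Sei08} showed that pure braids can act non-trivially on a blown-up rational surface, and that squared Dehn twists become trivial after a small change of the symplectic class. Part (2) of Theorem \ref{thm:1} reflects this fragility.

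\section{The product (definition and invariance)}\label{sec:product}

\subsection{Bounding cochains}
Fix $a,b\in H^2(M)$ with $a\cup b=0$.

\begin{definition}
A \textbf{cochain datum} is a triple $(\alpha,\beta,\zeta)$. Here $\alpha$ and $\beta$ are closed 2-forms representing $a$ and $b$, and $\zeta$ is a 3-form with $d\zeta=\alpha\wedge\beta$.
\end{definition}

Let $\pi:\UU\to\MM$ be an oriented $S^2$-bundle over a compact manifold, possibly with boundary. Let $\ev:\UU\to M$ be a smooth map which sends the fibres to a class $B$ with $a(B)=b(B)=0$. We omit $\ev^*$ from the notation. By the Gysin sequence, $\pi^*$ is an isomorphism on $H^1$. It is injective on $H^2$, with image the classes that vanish on the fibres. So there are a closed 2-form $\bar\alpha$ on $\MM$ and a 1-form $\lambda$ on $\UU$ with
\begin{equation}\label{eq:lambda}
\alpha=\pi^*\bar\alpha+d\lambda .
\end{equation}
Define a 1-form on $\MM$ by
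\begin{equation}\label{eq:h}
\hh=\pi_*(\zeta-\lambda\wedge\beta).
\end{equation}

\begin{lemma}\label{lem:h}
The form $\hh$ is closed, and its class does not depend on the choice of $(\bar\alpha,\lambda)$.
\end{lemma}

\begin{proof}
We have $d(\zeta-\lambda\wedge\beta)=\pi^*\bar\alpha\wedge\beta$, so $d\hh=b(B)\,\bar\alpha=0$.

Let $(\bar\alpha',\lambda')$ be a second solution of \eqref{eq:lambda}. Since $\pi^*$ is injective on $H^2$, we have $\bar\alpha-\bar\alpha'=d\mu_0$, and then $\lambda'-\lambda-\pi^*\mu_0$ is closed. Since $\pi^*$ is onto on $H^1$, it follows that $\lambda'-\lambda=\pi^*\mu+dg$ for a 1-form $\mu$ and a function $g$. So $\hh$ changes by $-b(B)\,\mu-d\pi_*(g\beta)$, which is exact.
\end{proof}

\begin{lemma}\label{lem:datum}
Given two cochain data, there is a class $z\in H^3(M)$ with the following property. For every family $(\pi,\ev)$ as above, the two classes $[\hh]$ differ by $\pi_*\ev^*z$.
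\end{lemma}

\begin{proof}
One passes from one datum to the other by three moves, none of which refers to the family.

The first move replaces $(\alpha,\zeta)$ by $(\alpha+d\nu,\zeta+\nu\wedge\beta)$. If we replace $\lambda$ by $\lambda+\nu$, then \eqref{eq:h} is unchanged.

The second replaces $(\beta,\zeta)$ by $(\beta+d\nu,\zeta+\alpha\wedge\nu)$. The integrand of \eqref{eq:h} changes by
\[
\alpha\wedge\nu-\lambda\wedge d\nu=\pi^*\bar\alpha\wedge\nu+d(\lambda\wedge\nu).
\]
Since $\nu$ is a 1-form, the first term has zero fibre integral. So $[\hh]$ is unchanged.

The third adds a closed form to $\zeta$. If its class is $z$, then $[\hh]$ changes by $\pi_*\ev^*z$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:product}}
Let $(a,b;B,B')$ be a defining system. Choose one cochain datum, and a tame $J$ which is regular for $B$ and $B'$. Formula \eqref{eq:h} gives classes $\hh_B\in H^1(\MM_B)$ and $\hh_{B'}\in H^1(\MM_{B'})$. For $c\in H^{2n-3}(M)$ we set
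\begin{equation}\label{eq:product}
\langle a,b,c\rangle_{B,B'}=\int_{\MM_B}\hh_B\cup c_B-\int_{\MM_{B'}}\hh_{B'}\cup c_{B'} .
\end{equation}

Lemma \ref{lem:h} applies to the cobordism between the moduli spaces for two choices of $J$. It shows that $\hh_B$ extends over this cobordism, as does $c_B$. By Stokes' theorem, each integral in \eqref{eq:product} is independent of $J$.

By Lemma \ref{lem:datum}, changing the cochain datum changes \eqref{eq:product} by $GW_B(z,c)-GW_{B'}(z,c)$. This is zero by \eqref{eq:matching}.

So \eqref{eq:product} depends on no choices. A symplectomorphism transports $J$, the oriented moduli spaces and the cochain datum, and therefore preserves it. \qed

\section{Families of blow-ups}\label{sec:families}

This section proves Proposition \ref{prop:forms}. We write $\omega_\C=\frac i2\,dx\wedge d\bar x$, and
\[
\sigma=\tfrac{i}{2\pi}\partial\bar\partial\log(1+|y|^2)
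\]
for the form of area one on $\P^1$. Pullbacks under the evident projections are not indicated.

\subsection{The surface}

\begin{lemma}\label{lem:S}
There is a smooth rational projective surface $S$, with a K\"ahler form $\omega_S$ in an integral class, which contains an open set biholomorphic to $T\times D$ on which
\[
\omega_S=A\,d\theta\wedge dt+K\omega_\C .
\]
Here $A$ and $K$ are positive constants, and $K$ may be taken as large as we like.
\end{lemma}

\begin{proof}
Let $S$ be the minimal resolution of $(T\times\P^1)/\pm1$, where $-1$ acts by negation on both factors. The quotient has eight nodes. The projection $S\to T/{\pm1}\cong\P^1$ has general fibre $\P^1$, so $S$ is rational.

Choose a round disc in $\C\subset\P^1$ whose closure is disjoint from its negative, and identify it with $D$ by an affine map. Then $T\times D$ embeds in $S$. On $T\times\P^1$ take an invariant product K\"ahler form, with constant coefficients on $T\times D$ and with factors of rational area. Resolve the nodes as in the Kummer construction. This changes the form only near the nodes, and we may give the exceptional curves small rational areas. The result is a K\"ahler form on $S$ in a rational class. Multiply it by a large, sufficiently divisible integer.
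\end{proof}

\subsection{A standard model for one singular fibre}
Let $N$ be the blow-up of $\{|x|<1\}\times\P^1$ at the point $(x,y)=(0,0)$. Let $F$ be the exceptional curve, and $F'$ the proper transform of $\{0\}\times\P^1$. Then
\[
F\cdot F=F'\cdot F'=-1,\qquad F\cdot F'=1 .
\]

\begin{lemma}\label{lem:eta}
There are a closed, compactly supported, real $(1,1)$-form $\eta$ on $N$ and a constant $K_0>0$ such that:
\begin{enumerate}
\item $-\eta$ is a compactly supported Poincar\'e dual of $F$;
\item the form $\rho=K_0\omega_\C+\sigma+\eta$ is semipositive, and it is positive on the tangent spaces of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a compactly supported function $\chi(x)$ on the unit disc, with $0\le\chi\le1$ and $\chi=1$ near $0$. On $N\setminus F$ put
\[
\varphi=\log\frac{|x|^2+|y|^2}{1+|y|^2},\qquad \eta=\tfrac i{2\pi}\partial\bar\partial(\chi\varphi).
\]
The function $\varphi$ is smooth there, including along $y=\infty$. The ratio $w=y/x$ is a holomorphic map $N\to\P^1$ which restricts to an isomorphism on $F$. Where $\chi\equiv1$ we have $\sigma+\eta=w^*\sigma$, so $\eta$ extends smoothly to $N$. By the Poincar\'e--Lelong formula, $\frac i{2\pi}\partial\bar\partial(\chi\varphi)=\eta+[F]$ as currents. Since $\chi\varphi$ has compact support, (1) follows.

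Near $x=0$ we have $\rho=K_0\omega_\C+w^*\sigma$, which is semipositive and positive on $F$. Outside the support of $\chi$ we have $\rho=K_0\omega_\C+\sigma$. What remains lies over a compact annulus. On the fibres over this annulus, $\sigma+\eta$ restricts to the positive form $(1-\chi)\sigma+\chi\,w^*\sigma$. So $\rho$ is positive there when $K_0$ is large.
\end{proof}

From now on we fix $\omega_S$ with $K>2K_0$.

\subsection{Moving the centres}
For $\xi\in\C$ with $|\xi|\le3$, let $X_\xi$ be the blow-up of $D\times\P^1$ at the three points
\[
(x_1,0),\quad(x_2,\infty),\quad(x_3,0),\qquad\text{where }(x_1,x_2,x_3)=(0,\xi,6).
\]
These points are distinct even when $\xi=0$, so the $X_\xi$ form a smooth family of complex surfaces. On the part of $X_\xi$ where $|x-x_i|<1$ there is a holomorphic map $q_i$ to $N$, depending smoothly on $\xi$. It covers $(x,y)\mapsto(x-x_i,y)$ for $i=1,3$, and $(x,y)\mapsto(x-x_2,1/y)$ for $i=2$. Note that $y\mapsto1/y$ preserves $\sigma$.

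Now let $\xi(t)$ be a smooth loop in $\{|\xi|\le3\}$. Define a closed manifold $Y_\xi$ from $S\times\P^1$ by replacing $\{(\theta,t)\}\times D\times\P^1$ with $X_{\xi(t)}$, for each $(\theta,t)\in T$. The $q_i$ assemble to smooth maps
\[
q_i:U_i\to N,\qquad U_i=\{|x-x_i(t)|<1\}\subset Y_\xi .
\]
Let $\eta_i=q_i^*\eta$, extended by zero, and define a closed form on $Y_\xi$ by
\begin{equation}\label{eq:omega}
\omega_\xi^s=\omega_S+2\sigma+s(\eta_1+\eta_2+\eta_3).
\end{equation}

\begin{lemma}\label{lem:symplectic}
The form $\omega_\xi^s$ is symplectic if $0<s<1$. It is also symplectic if $s=1$ and $|\xi(t)|=3$ for all $t$. In either case, if $\xi$ is constant then it is K\"ahler.
\end{lemma}

\begin{proof}
Only the part over $T\times D$ needs attention. We first restrict the form to one surface $X_{\xi(t)}$. Take a point of this surface. Let $I$ be the set of those $i$ for which it lies in $U_i$, and put $m=|I|$. The set $U_3$ is disjoint from $U_1$ and $U_2$, so $m\le2$. If $|\xi(t)|=3$, then $m\le1$. In both cases of the lemma, therefore, $ms<2$. At our point the restricted form equals
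\[
\big[(K-msK_0)\,\omega_\C+(2-ms)\,\sigma\big]+s\sum_{i\in I}q_i^*\rho .
\]
Every term is semipositive. The bracket is the pullback of a positive form on $D\times\P^1$, so its null vectors are the vectors tangent to an exceptional curve. On the $i$-th exceptional curve, $q_i^*\rho$ is positive. Hence the restriction to $X_{\xi(t)}$ is K\"ahler.

Over $T\times D$ we have $\omega_\xi^s=A\,d\theta\wedge dt+\Omega$, where $\Omega$ is pulled back from the five-manifold obtained by forgetting $\theta$. So $\Omega^3=0$, and
\[
(\omega_\xi^s)^3=3A\,d\theta\wedge dt\wedge\Omega^2 .
\]
The right-hand side depends only on the restrictions of $\Omega$ to the surfaces $X_{\xi(t)}$. By the first paragraph it is a volume form. If $\xi$ is constant, the part over $T\times D$ is the K\"ahler product $T\times X_\xi$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:forms}}
Let $Y_k$ and $\omega_k^s$ be given by the loop $\xi(t)=3e^{2\pi ikt}$. By Lemma \ref{lem:symplectic}, $\omega_k^s$ is symplectic for $0<s\le1$. The manifold $Y_0$ is the blow-up of $S\times\P^1$ along three disjoint elliptic curves. It is a rational projective 3-fold, and the forms $\omega_0^s$ are K\"ahler.

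The sets $U_i\subset Y_k$ are disjoint, and the maps
\begin{equation}\label{eq:chart}
(\theta,t,q_i):U_i\to T\times N
\end{equation}
are diffeomorphisms. They take $E_i$ to $T\times F$ and $E_i'$ to $T\times F'$. By Lemma \ref{lem:eta}, the form
\[
\varepsilon_i:=-\eta_i
\]
represents $e_i$. So $[\omega_k^1]=[\omega_S]+2[\sigma]-e_1-e_2-e_3$ is integral.

Finally, consider the loops
\[
\xi_v(t)=3(1-v)e^{2\pi ikt}+3v,\qquad 0\le v\le1 .
\]
The manifolds $Y_{\xi_v}$ form a smooth bundle over $[0,1]$. A trivialization of it gives a diffeomorphism $Y_k\cong Y_0$. For each $s$, formula \eqref{eq:omega} defines a closed form on the total space of this bundle. So the class of $\omega^s_{\xi_v}$ is independent of $v$, which gives (1). For $s<1$, Lemma \ref{lem:symplectic} shows that every $\omega_{\xi_v}^s$ is symplectic, which gives (2). \qed

\begin{remark}
When $\xi(t)=0$, the surface $X_{\xi(t)}$ has a fibre with three components, and the middle one has area $2-2s$. This is why the unbraiding cannot be carried out in this way at $s=1$.
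\end{remark}

\section{Computation (I): the lines of $Y_k$}\label{sec:lines}

From here to the end of Section \ref{sec:mainterm} we work with $(Y_k,\omega_k)$. Give $T\times N$ the product K\"ahler form
\begin{equation}\label{eq:model}
A\,d\theta\wedge dt+(K\omega_\C+2\sigma+\eta).
\end{equation}
For $i=1,3$ the chart \eqref{eq:chart} is a symplectomorphism onto this model. For $i=2$, put $x'=x-x_2(t)$. Then
\[
K\tfrac i2\,dx\wedge d\bar x=K\tfrac i2\,dx'\wedge d\bar x'+dH\wedge dt,
\qquad H=K\,\mathrm{Im}\big(\bar x'\,\dot x_2(t)\big).
\]
So the chart becomes a symplectomorphism once $\theta$ is replaced by $\theta+H/A$. This correction is the identity on $E_2\cup E_2'$, where $x'=0$.

Choose a tame $J$ on $Y_k$ which, in these symplectic charts, is the product complex structure near each $E_i\cup E_i'$.

\begin{lemma}\label{lem:moduli}
The $J$-spheres in the class $F_i$ are exactly the spheres $\{\tau\}\times F\subset E_i$, for $\tau\in T$. They are regular, and $\MM_{F_i}=T$ with its complex orientation. The same holds for $F_i'$, with $F'$ and $E_i'$ in place of $F$ and $E_i$.
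\end{lemma}

\begin{proof}
By Lemma \ref{lem:eta}(1),
\[
\omega_k(F_i)=-F\cdot F=1,\qquad \omega_k(F_i')=2-F\cdot F'=1 .
\]The submanifold $E_i$ is a complex hypersurface in a region where $J$ is integrable, and $F_i\cdot E_i=-1$. By positivity of intersections, a $J$-sphere in the class $F_i$ lies in $E_i=T\times F$. Its projection to $T$ is constant. Its projection to $F$ has degree one, because its area is one.

Along such a sphere the tangent bundle is $\OO(2)\oplus\OO\oplus\OO(-1)$. So $c_1(F_i)=1$, and the sphere is regular \cite[Lemma 3.3.1]{MS}. The linearized operator is complex linear, so the moduli space has its complex orientation. Since $F_i'\cdot E_i'=-1$, the same argument applies to $F_i'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lines}]
We have just checked that $F_i$ and $F_i'$ are line classes. Their evaluation maps are orientation-preserving diffeomorphisms onto $E_i$ and $E_i'$. These are symplectic submanifolds, so their classes are non-zero.
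\end{proof}

\section{Computation (II): cancelling the ambiguity}\label{sec:ambiguity}

Here we prove Lemma \ref{lem:system}.

\subsection{The vanishing condition}
The forms $\varepsilon_2$ and $\varepsilon_3$ vanish on $U_1$, so $e_2$ and $e_3$ vanish on $F_1$ and $F_1'$. It remains to show that $e_2^2=e_3^2$.

Choose a point $o\in F\setminus F'$, and let $\Sigma_i\subset U_i$ be the torus $T\times\{o\}$. The map $p$ takes $\Sigma_i$ diffeomorphically onto $\Delta_i$. Since $\int_N\eta^2=F\cdot F=-1$,
\begin{equation}\label{eq:square}
\varepsilon_i^2\ \text{ is a Poincar\'e dual of }-\Sigma_i,\text{ with compact support in }U_i .
\end{equation}
The group $H^2(Y_k)$ is spanned by the $e_j$ and by classes pulled back from $S\times\P^1$. Every $\varepsilon_j$ restricts to zero on $\Sigma_i$. The images of $\Sigma_2$ and $\Sigma_3$ in $S\times\P^1$ are homotopic. Hence $[\Sigma_2]=[\Sigma_3]$ in real homology, and $e_2^2=e_3^2$.

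\subsection{The matching condition}
For $\gamma\in H^1(T;\Z)$, let $\gamma e_i\in H^3(Y_k;\Z)$ be the Gysin image of $\gamma$ under $E_i\subset Y_k$. If we regard $\gamma$ as a constant 1-form in $(\theta,t)$, then $\gamma e_i$ is represented by $\gamma\wedge\varepsilon_i$.

\begin{lemma}\label{lem:H3}
Every class in $H^3(Y_k;\Z)$ can be written uniquely as $c=\gamma_1e_1+\gamma_2e_2+\gamma_3e_3$. For this class,
\begin{equation}\label{eq:cB}
c_{F_1}=-\gamma_1,\qquad c_{F_1'}=\gamma_1\qquad\text{in }H^1(T).
\end{equation}
\end{lemma}

\begin{proof}
The space $S\times\P^1$ is obtained from $Y_k$ by collapsing each $E_i$ onto a torus. Since $S$ is simply connected, $H^3(S\times\P^1;\Z)=0$. The Mayer--Vietoris sequence of the collapse then shows that the restriction
\[
H^3(Y_k;\Z)\longrightarrow\bigoplus_iH^3(E_i;\Z)=\bigoplus_iH^1(T;\Z)\otimes H^2(F;\Z)
\]
is injective. It sends $\gamma e_i$ to $-\gamma\otimes PD[\mathrm{pt}]$ in the $i$-th summand, and to zero in the others. This proves the first claim. Formula \eqref{eq:cB} follows from Lemma \ref{lem:moduli}, because $e_1(F_1)=-1$ and $e_1(F_1')=1$.
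\end{proof}

By \eqref{eq:cB}, passing from $F_1$ to $F_1'$ changes the sign of both factors in the integral which defines $GW$. Both moduli spaces are $T$ with the same orientation. So $GW_{F_1}=GW_{F_1'}$, and Lemma \ref{lem:system} is proved. \qed

\section{Computation (III): the main term}\label{sec:mainterm}

Put $a=e_2+e_3$ and $b=e_2-e_3$. We take a cochain datum with $\alpha=\varepsilon_2+\varepsilon_3$ and $\beta=\varepsilon_2-\varepsilon_3$, so that
\[
d\zeta=\varepsilon_2^2-\varepsilon_3^2 .
\]
All the spheres in the classes $F_1$ and $F_1'$ lie in $U_1$, where $\alpha$ vanishes. So we may take $\bar\alpha=0$ and $\lambda=0$ in \eqref{eq:lambda}. Then $\hh_{F_1}$ and $\hh_{F_1'}$ are the fibre integrals of $\zeta$ over $F$ and over $F'$. For $c=\sum\gamma_ie_i$, formulas \eqref{eq:product} and \eqref{eq:cB} give
\begin{equation}\label{eq:sum}
\langle a,b,c\rangle_{F_1',F_1}=\int_T(\hh_{F_1'}+\hh_{F_1})\cup\gamma_1 .
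\end{equation}
Thus the two halves of the singular fibre recombine into a whole fibre of $p$. This lets us finish the computation in $S$.

\begin{lemma}\label{lem:linking}
In $H^1(T)$ we have $\hh_{F_1'}+\hh_{F_1}=\pm k\,[dt]$.
\end{lemma}

\begin{proof}
Let $\ell\subset T$ be a coordinate circle, and put $\ell'=\ell\times\{\tfrac12\}\subset T\times D$. The cycle $F+F'$ is homologous in $N$ to $\{\frac12\}\times\P^1$, and $\zeta$ is closed on $U_1$. So
\[
\int_\ell(\hh_{F_1'}+\hh_{F_1})=\int_{p^{-1}(\ell')}\zeta .
\]

Since $S$ is simply connected, $\ell'$ bounds a smooth singular disc $\Gamma\to S$. We make it transverse to the tori $\Delta_i$. The map $p$ is a submersion except along the tori $E_i\cap E_i'$, where its differential has image $T\Delta_i$. So the fibre product $\widehat\Gamma=\Gamma\times_SY_k$ is a compact oriented four-manifold. Its boundary is $p^{-1}(\ell')$, which misses $U_2$ and $U_3$. Stokes' theorem and \eqref{eq:square} give
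\[
\int_{p^{-1}(\ell')}\zeta=\int_{\widehat\Gamma}(\varepsilon_2^2-\varepsilon_3^2)
=\widehat\Gamma\cdot(\Sigma_3-\Sigma_2)=\Gamma\cdot(\Delta_3-\Delta_2).
\]
This is the linking number of $\ell'$ with $\Delta_3-\Delta_2$ in $S$. Up to orientation, $\Delta_3-\Delta_2$ bounds the chain
\[
T\times[0,1]\to T\times D,\qquad(\theta,t,v)\mapsto\big(\theta,\,t,\,(1-v)x_2(t)+v\,x_3(t)\big).
\]
The linking number is therefore, up to sign, the intersection number of $\ell'$ with this chain. That in turn is the difference of the winding numbers of $x_2$ and $x_3$ about $\frac12$ as $\ell$ is traversed. By \eqref{eq:braid}, it is $0$ for the $\theta$-circle and $k$ for the $t$-circle.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mainterm}]
By \eqref{eq:sum} and Lemma \ref{lem:linking},
\[
\langle a,b,c\rangle_{F_1',F_1}=\pm k\int_Tdt\wedge\gamma_1 .
\]
By Lemma \ref{lem:H3}, the class $\gamma_1$ runs over $H^1(T;\Z)$ as $c$ runs over $H^3(Y_k;\Z)$.
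\end{proof}

\section{Computation (IV): the product of three spheres}\label{sec:spheres}

We now prove Theorem \ref{thm:2}. The argument follows McDuff's \cite{McD87}, in the mapping-space formulation of \cite{SW}. Their invariants need odd cohomology, which $M=S^2\times S^2\times S^2$ does not have. We use the torsion group $\pi_4(S^3)=\Z/2$ instead.

\subsection{The diffeomorphism}
Identify each factor with $\P^1$, and write $\omega=\sigma_1+\sigma_2+\sigma_3$. Choose a smooth map $g:\P^1\times\P^1\to SU(2)$ which equals $1$ on $(\{0\}\times\P^1)\cup(\P^1\times\{0\})$, and for which the induced map $S^4\to SU(2)$ generates $\pi_4(S^3)$. Define
\[
f(x,y,z)=\big(x,\,y,\,g(x,y)\cdot z\big).
\]
This diffeomorphism is the identity on the three coordinate spheres through $(0,0,0)$. So it acts trivially on cohomology.

For $R\ge1$, the forms $\omega^R=R(\sigma_1+\sigma_2)+\sigma_3$ and $f_*\omega^R=R(\sigma_1+\sigma_2)+f_*\sigma_3$ are symplectic. The forms $\sigma_3$ and $f_*\sigma_3$ agree on the fibres of the projection to the first two factors. So for large $R$, the segment from $\omega^R$ to $f_*\omega^R$ consists of symplectic forms. Thus $\omega$ and $f_*\omega$ are deformation equivalent.

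\subsection{The invariant}
Let $B$ be the class of the first factor. Let $J$ be tamed by a symplectic form cohomologous to $\omega$. Define $\NN(J)$ to be the space of parametrized $J$-spheres $u=(u_1,u_2,u_3):\P^1\to M$ in the class $B$ such that
\begin{equation}\label{eq:constraints}
u_1(0)=0,\qquad u_1(1)=1,\qquad u_1(\infty)=\infty,\qquad u_3(0)=0 .
\end{equation}
Its expected dimension is $6+2c_1(B)-8=2$.

The class $B$ has the least possible positive area. So these spheres are simple, and any sequence of them has a subsequence which converges after reparametrization. The three marked points cannot collide in the limit, because they map to disjoint closed sets. Hence the reparametrizations also subconverge, and $\NN(J)$ is compact. The same holds when $J$ and the form vary in a compact path, provided the cohomology class is fixed.

Let $\Omega^2_0S^2$ be the space of based maps $S^2\to S^2$ of degree zero. If $J$ is regular and the constraints \eqref{eq:constraints} are transverse, then the map $u\mapsto u_3$ defines a class
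\[
\kappa(J)\in H_2(\Omega^2_0S^2;\Z/2).
\]
Suppose that two such almost complex structures are tamed by isotopic forms. Then a generic path between them, tamed along the isotopy, gives a compact cobordism with a map to $\Omega_0^2S^2$ \cite[\S\S3.1, 3.4]{MS}. So they have the same $\kappa$.

\subsection{Proof of Theorem \ref{thm:2}}
Let $J_0$ be the product complex structure. Its spheres in the class $B$ are the maps $x\mapsto(\psi(x),y,z)$, with $\psi$ a M\"obius transformation and $y,z$ constant. They are regular. The spheres for $f_*J_0$, which is tamed by $f_*\omega$, are their images under $f$. Since $g(0,y)=1$, in both cases the constraints \eqref{eq:constraints} are transverse, and they say that $\psi=\mathrm{id}$ and $z=0$. So in both cases $\NN$ is the sphere with coordinate $y$.

For $J_0$, the map $\NN\to\Omega_0^2S^2$ is constant, so $\kappa(J_0)=0$. For $f_*J_0$ it is
\[
y\longmapsto\big(x\mapsto g(x,y)\cdot0\big).
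\]
The Hopf map $SU(2)\to\P^1$ is an isomorphism on $\pi_4$. So this sphere generates $\pi_2(\Omega^2_0S^2)=\pi_4(S^2)=\Z/2$.

It remains to see that the generator is non-zero in homology. The space $\Omega^2_0S^2$ is a connected $H$-space with fundamental group $\pi_3(S^2)=\Z$. Let $\widetilde\Omega$ be its universal cover. Multiplying the covering map by a generating loop gives a weak equivalence $S^1\times\widetilde\Omega\to\Omega_0^2S^2$. By the Hurewicz theorem $H_2(\widetilde\Omega;\Z)=\Z/2$. Hence the generator of $\pi_2$ is non-zero in $H_2(\widetilde\Omega;\Z/2)$, and by the K\"unneth formula also in $H_2(\Omega_0^2S^2;\Z/2)$.

So $\kappa(f_*J_0)\neq\kappa(J_0)$, and $f_*\omega$ is not isotopic to $\omega$. \qed

\begin{thebibliography}{LWXZ}

\bibitem[FS]{FS} R.~Fintushel and R.~Stern, \emph{Symplectic surfaces in a given homology class}, J. Differential Geom. \textbf{52} (1999), 203--222.

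\bibitem[LL]{LL} T.-J.~Li and A.-K.~Liu, \emph{Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$}, J. Differential Geom. \textbf{58} (2001), 331--370.

\bibitem[LWXZ]{LWXZ} J.~Lin, W.~Wu, Y.~Xie and B.~Zhang, \emph{Dax invariants, light bulbs, and isotopies of symplectic structures}, preprint (2025).

\bibitem[Mat]{Mat} T.~Matsusaka, \emph{Polarized varieties with a given Hilbert polynomial}, Amer. J. Math. \textbf{94} (1972), 1027--1077.

\bibitem[McD87]{McD87} D.~McDuff, \emph{Examples of symplectic structures}, Invent. Math. \textbf{89} (1987), 13--36.

\bibitem[McD98]{McD98} D.~McDuff, \emph{From symplectic deformation to isotopy}, Topics in symplectic 4-manifolds (Irvine, CA, 1996), International Press, 1998, 85--99.

\bibitem[MS]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc. Colloq. Publ. \textbf{52}, 2012.

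\bibitem[Rua]{Rua} Y.~Ruan, \emph{Symplectic topology on algebraic 3-folds}, J. Differential Geom. \textbf{39} (1994), 215--227.

\bibitem[RB]{RB} N.~Rubin-Blaier, \emph{The quantum Johnson homomorphism and symplectomorphism of 3-folds}, arXiv:1712.00339.

\bibitem[Sal]{Sal} D.~Salamon, \emph{Uniqueness of symplectic structures}, Acta Math. Vietnam. \textbf{38} (2013), 123--144.

\bibitem[Sei08]{Sei08} P.~Seidel, \emph{Lectures on four-dimensional Dehn twists}, Symplectic 4-manifolds and algebraic surfaces, Lecture Notes in Math. \textbf{1938}, Springer, 2008, 231--267.

\bibitem[Sei14]{Sei14} P.~Seidel, \emph{Abstract analogues of flux as symplectic invariants}, M\'em. Soc. Math. Fr. \textbf{137} (2014).

\bibitem[SW]{SW} I.~Smith and A.~Ward, \emph{Mapping-space Gromov--Witten classes and the Fano variety of lines}, arXiv:2611.05324.

\bibitem[T4]{T4} \emph{Infinitely many nonisotopic symplectic forms on the four-torus}, arXiv:2612.10462.

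\end{thebibliography}

\end{document}
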